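\documentclass[leqno,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\sn}{\smallskip\noindent}

\title{Weil reciprocity on generic curves and Zariski--Nagata purity}
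\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Zariski--Nagata purity and the Abbes--Saito formula for reciprocity sheaves, for every effective divisor on a smooth variety over a perfect field. Neither normal crossings nor resolution of singularities is assumed. On a normal variety we show that purity fails by at most the Jacobian ideal. We also identify the Chow group of $0$-cycles of a normal quasi-projective variety with a Chow group with explicit modulus. This is the cycle-theoretic form of a conjecture of Bloch and Srinivas.
\end{abstract}

\section{Introduction}

K.\ R\"ulling and S.\ Saito developed in \cite{RS0}, \cite{RS1}, \cite{RS2}, \cite{RS3} a ramification theory for the reciprocity sheaves of \cite{KSY1}, \cite{KSY2} over a perfect field $k$. Examples of such a sheaf $F$ are smooth commutative algebraic groups, the K\"ahler differentials $\Omega^q$, and $H^1_{\text{\'et}}(-,\mathbb{Q}/\mathbb{Z})$. Let $D$ be an effective Cartier divisor on a smooth variety $X$, with complement $U$. The theory provides a subgroup $\tF(X,D)\subset F(U)$ of sections whose ramification is bounded by $D$. Membership in it is a condition on all curves, over all function fields, in a compactification of $X$. The theory also attaches to $a\in F(U)$ a conductor $c_\eta(a)$ at each point $\eta$ of codimension one. For characters this is the Artin conductor of Kato and Matsuda. \textit{Zariski--Nagata purity} is the equivalence
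\[
 a\in \tF(X,D)\quad\Longleftrightarrow\quad c_\eta(a)\le v_\eta(D)\ \text{ for all generic points $\eta$ of $D$}.
\]

It is known when the support of $D$ is smooth (\cite{Sai1}, Cor.\ 8.6), and when $D$ is a reduced simple normal crossings divisor (\cite{Sai2}, Thm.\ 2.3). The main theorem of \cite{RS1} gives it when $(X,D)$ is an open part of a smooth projective variety equipped with a divisor whose support has simple normal crossings. The Abbes--Saito formula of \cite{RS3} is proved under the same hypothesis, and the cut-by-curves criterion of \cite{RS1} assumes in addition resolution of singularities in a range of dimensions. In positive characteristic such compactifications are not known to exist, and in no characteristic do these results cover a divisor without normal crossings. The purpose of this note is to remove all of these hypotheses.

The method comes from T.\ Hiranouchi's additive variant \cite{Hir} of Somekawa's $K$-groups \cite{Som} (see also \cite{IR}). There, Weil reciprocity is imposed subject to an inequality between the pole order of the additive argument and the order of vanishing of $1-f$ and of the other arguments. The comparison with K\"ahler differentials is made by examining the local symbols one closed point at a time and then adding them up. For a morphism $\varphi$ from a projective curve $C$ to a proper variety $X$, the corresponding two steps for $a\in F(U)$ read as follows.

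\sn
\textit{The modulus condition}: If the ramification of $a$ near $\varphi(P)$ is bounded by $D$ and $f\equiv 1$ modulo $\varphi^*D$ at $P$, then the local symbol $(\varphi^*a,f)_P$ vanishes.

\sn
\textit{The Weil reciprocity law}: If $f$ is a unit at the points above $D$, then
\begin{equation}\label{eq:WR}
 a(\varphi_*\dv f) = -\sum_{P\in\varphi^{-1}(D)}(\varphi^*a,f)_P .
\end{equation}

\smallskip\noindent
The conductors control the right-hand side only for curves which meet $D$ at its generic points. The left-hand side, however, is the value of $a$ on a $0$-cycle, and so it specializes in families. We write $\dv f$ as a difference of two complete intersections whose equations agree modulo $D$, and then move the curve to generic position. This gives the following.

\begin{theorem}[Thm.\ \ref{thm:main}]\label{thm:A}
Let $D$ be any effective Cartier divisor on a smooth variety $X$ over a perfect field, and let $a\in F(X\ssm D)$. The following are equivalent.

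\sn
$\mathrm{(i)}$ $a\in\tF(X,D)$.

\sn
$\mathrm{(ii)}$ $c_\eta(a)\le v_\eta(D)$ for all generic points $\eta$ of $D$.

\sn
$\mathrm{(iii)}$ $p_1^*a-p_2^*a$ extends to the dilatation $(X\times X)^{(D)}$.

\sn
If $F$ has level $n$, they are also equivalent to the validity of $\mathrm{(ii)}$ after every pull-back to a smooth variety of dimension at most $n$.
\end{theorem}

Purity is false for singular $X$: already for differential forms of top degree its failure detects non-rational singularities (\cite{RS1}, Introduction). We bound the failure, uniformly in $F$, by the Jacobian ideal $\J_X$.

\begin{theorem}[Thm.\ \ref{thm:normal}]\label{thm:B}
Let $X$ be a normal variety over a perfect field and $D\subsetneq X$ a closed subscheme with smooth complement $U$. Let $X'$ be the blow-up of $\I_D\J_X$ and $E$ its exceptional divisor. If $a\in F(U)$ satisfies $c_\eta(a)\le v_\eta(D)$ at all points $\eta\in D$ of codimension one in $X$, then $a\in\tF(X',E)$.
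\end{theorem}

The same complete intersections apply to Chow groups. S.\ Bloch and V.\ Srinivas conjectured that the $0$-cycles of a normal variety can be computed on a desingularization, relative to a sufficiently thick exceptional divisor (see the introduction of \cite{Mor}). For surfaces this is the theorem of Krishna and Srinivas \cite{KrS}. The formulation with the Chow group with modulus of \cite{KeS} is studied in \cite{Mor}, \cite{GK}, \cite{GhK}. To our knowledge it has been proved only under restrictions on the base field or on the variety, and without an explicit modulus.

\begin{theorem}[Cor.\ \ref{cor:BS}]\label{thm:C}
Let $X$ be a normal quasi-projective variety over a perfect field, with reduced singular locus $Z$. Let $\pi:X'\to X$ be a proper birational morphism which is an isomorphism over $X\ssm Z$, and let $E$ be a closed subscheme with support $\pi^{-1}(Z)$. If $\I_E\subset \I_Z\J_X\O_{X'}$, then
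\[
 \CH_0(X)\stackrel{\simeq}{\longrightarrow}\CH_0(X'|E).
\]
\end{theorem}

\noindent
We make no assertion about the version of the conjecture for relative $K_0$.

Several ingredients have precedents. Embedding a normalized curve in $X\times\PP^N$ and enlarging it to a complete intersection is a familiar step in the study of $0$-cycles on singular varieties (cf.\ \cite{BK}, \cite{BKS}). The use of the Jacobian ideal as a uniform conductor is in the spirit of Lipman and Sathaye \cite{LS}. The link between local symbols and automorphisms close to the identity appears in \cite{RS1}, Sect.\ 3 and \cite{RS3}. The proof of Lemma \ref{lem:toAS} uses relative Picard groups in the manner of \cite{SV} and \cite{Sai1}. For \'etale sheaves, a pull-back inequality for conductors along arbitrary divisors is due to H.\ Hu \cite{Hu}.

\sn
\textit{Outline of this paper.}
In Section \ref{sec:symbols} we collect the facts on reciprocity sheaves and local symbols that we use. The purity theorem of \cite{RS1} is not among them. In Section \ref{sec:ci} we extend a function on a curve to a complete intersection containing the curve. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:purity}, and Theorem \ref{thm:C} in Section \ref{sec:chow}.

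\smallskip
Throughout, a \textit{variety} is an integral separated scheme of finite type over a field. A \textit{regular curve} over a field $K$ is an integral regular projective $K$-scheme of dimension one. For a $K$-scheme $Y$ of finite type and pure dimension $e$, we put $\J_Y:=\Fitt_e(\Omega^1_{Y/K})$. This ideal defines the non-smooth locus of $Y$. It is compatible with extension of $K$ and with pull-back to $Y\times\PP^N$.

\section{Reciprocity sheaves and local symbols}\label{sec:symbols}

Let $k$ be a perfect field. A \textit{function field} is a finitely generated extension of $k$. A \textit{modulus pair} $(X,D)$ consists of a separated $k$-scheme $X$ of finite type and an effective Cartier divisor $D$ such that $U=X\ssm D$ is smooth. It is \textit{proper} if $X$ is proper. A \textit{reciprocity sheaf} is a Nisnevich sheaf with transfers $F$ on smooth $k$-schemes such that every section $a\in F(U)$ has a proper modulus pair $(X,D)$ with $X\ssm D=U$ as a \textit{modulus} \cite{KSY2}. We use this notion only through Proposition \ref{prop:modulus} below.

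We fix such an $F$ and extend it to essentially smooth schemes by taking colimits. A $0$-cycle $z$ on $U_K$ is a finite correspondence from $\Spec K$ to $U$, and we write $a(z):=z^*a\in F(K)$.

\begin{theorem}[\cite{Sai1}, Thm.\ 0.2, Thm.\ 3.1]\label{thm:saito}
Let $T$ be a connected essentially smooth $k$-scheme. Then $F(T)\to F(k(T))$ is injective. If $T$ is smooth, its image is the intersection of the groups $F(\O_{T,t})$ over the points $t$ of codimension one.
\end{theorem}

For an arbitrary modulus pair $(X,D)$, the group $\tF(X,D)$ consists of the sections $a\in F(U)$ having a modulus of the form $(\ol X,\ol D+B)$. Here $\ol D$ and $B$ are effective Cartier divisors with $X=\ol X\ssm B$ and $\ol D|_X=D$.

\begin{proposition}[\cite{KSY2}; see \cite{RS1}, Sect.\ 1.2, 2.2]\label{prop:modulus}
$\mathrm{(i)}$ A proper modulus pair $(X,D)$ is a modulus for $a\in F(U)$ if and only if $a(\varphi_*\dv f)=0$ for every function field $K$, every $K$-morphism $\varphi:C\to X_K$ from a regular curve with $\varphi(C)\not\subset D_K$, and every $f\in K(C)^\times$ with $f\equiv1$ modulo $\varphi^*D$.

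\sn
$\mathrm{(ii)}$ A morphism $h:Z\to X$ for which $(Z,h^*D)$ is a modulus pair induces a map $\tF(X,D)\to\tF(Z,h^*D)$. On \'etale $X$-schemes these groups form a Nisnevich sheaf. For smooth $X$ we have $\tF(X,\emptyset)=F(X)$.
\end{proposition}

\noindent
Statement (i) is usually given for normalizations of curves in $X_K$, together with Theorem \ref{thm:saito}. The case of a general $\varphi$ follows by taking the norm of $f$.

Let $\eta$ be a point of codimension one on a normal variety $X$, and let $a\in F(k(X))$. The \textit{conductor} $c_\eta(a)$ is the least $n\ge0$ with $a\in\tF(\Spec\O^h_{X,\eta},n\eta)$. It is finite (\cite{RS0}; \cite{RS1}, Introduction). By the sheaf property in (ii), $c_\eta(a)\le n$ holds if and only if $a\in\tF(V,n\ol{\{\eta\}}\cap V)$ for some smooth open neighborhood $V$ of $\eta$.

\begin{proposition}[\cite{KSY1}, Prop.\ 5.2.1; \cite{RS0}, Sect.\ 4]\label{prop:symbol}
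Let $C$ be a regular curve over a function field $K$. For a closed point $P$, let $\O_P^h$ be the henselian local ring, $\m_P$ its maximal ideal and $K_P$ its fraction field. There are bilinear pairings
\[
 (-,-)_P:F(K_P)\times K_P^\times\to F(K)
\]
with the following properties.

\sn
$\mathrm{(a)}$ For each $a$, we have $(a,1+\m_P^r)_P=0$ for $r\gg0$.

\sn
$\mathrm{(b)}$ $(a,f)_P=v_P(f)\Tr_{K(P)/K}(a(P))$ for $a\in F(\O_P^h)$.

\sn
$\mathrm{(c)}$ $\sum_P(a,f)_P=0$ for $a\in F(K(C))$ and $f\in K(C)^\times$.

\sn
$\mathrm{(d)}$ The pairing depends only on the $K$-algebra $\O_P^h$. In particular it is invariant under the $K$-automorphisms of $\O_P^h$.
\end{proposition}

\noindent
The reciprocity law (\ref{eq:WR}) is the combination of (b) and (c).

\begin{definition}\label{def:branch}
Let $X$ be a $k$-variety and $D\subsetneq X$ a closed subscheme with smooth complement $U$. A \textit{branch} of $(X,D)$ consists of a regular curve $C$ over a function field $K$, a closed point $P\in C$, and a $k$-morphism $\varphi:\Spec\O_{C,P}\to X$ which sends the generic point into $U$ and $P$ into $D$. The branch is \textit{generic} if $\varphi(P)$ has codimension one in $X$ and $K(P)/K$ is separable. A section $a\in F(U)$ is \textit{bounded by $D$} on the branch if
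\[
 (\varphi^*a,f)_P=0\quad\text{for all } f\in1+\I_D\O_{C,P}.
\]
\end{definition}

\begin{lemma}\label{lem:bounded}
$\mathrm{(i)}$ If $(X,D)$ is a modulus pair and $a\in\tF(X,D)$, then $a$ is bounded by $D$ on every branch.

\sn
$\mathrm{(ii)}$ If $X$ is normal, $\eta\in D$ has codimension one in $X$, and $c_\eta(a)\le v_\eta(D)$, then $a$ is bounded by $D$ on every branch with $\varphi(P)=\eta$.
\end{lemma}
\begin{proof}
(i) Take a modulus $(\ol X,\ol D+B)$ as above and extend $\varphi$ to $C\to\ol X$. Let $f\in1+\I_D\O_{C,P}$ and let $r$ be large. By the approximation theorem there is $g\in K(C)^\times$ with $g/f\in1+\m_P^r$ and with $g\in1+\m_Q^r$ at the other points $Q$ above $\ol D+B$. Since $\varphi(P)\notin B$, we have $g\equiv1$ modulo $\varphi^*(\ol D+B)$. Hence $a(\varphi_*\dv g)=0$. By (\ref{eq:WR}) and Proposition \ref{prop:symbol} (a), this element equals $-(\varphi^*a,f)_P$.

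\sn
(ii) Apply (i) on a neighborhood of $\eta$.
\end{proof}

\section{Complete intersection curves}\label{sec:ci}

In this section $K$ is an arbitrary field. Let $Y$ be a projective $K$-scheme of pure dimension $e\ge2$ with a very ample sheaf $\O(1)$. A \textit{form} of degree $n$ is a global section of $\O(n)$, and $V(G_1,\dots,G_j)$ denotes the common zero scheme of forms $G_1,\dots,G_j$. For a coherent ideal $\I$ and finitely many closed points $y$, Serre's vanishing theorem shows that
\begin{equation}\label{eq:serre}
 H^0(Y,\I(n))\longrightarrow\bigoplus_y\I(n)\otimes K(y)
\end{equation}
is surjective for $n\gg0$.

We fix a regular curve $C$ embedded in $Y$, and we assume that $Y$ is smooth at the generic point of $C$. Then $\I_C/\I_C^2$ has rank $e-1$.

\begin{lemma}\label{lem:fitting}
Let $P\in C$ be a closed point. Put $I=(\I_C)_P$ and $\O=\O_{C,P}$. Suppose that $g_1,\dots,g_{e-1}\in I$ map to a basis of $I/I^2$ modulo torsion, and let $J\subset\O_{Y,P}$ be the annihilator of $I/(g_1,\dots,g_{e-1})$. Then
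\[
 0\ne\J_Y\O\subset J\O .
\]
\end{lemma}
\begin{proof}
The ideal $\J_Y\O$ is non-zero because $Y$ is smooth at the generic point of $C$. Embed a neighborhood of $P$ as a closed subscheme of $\A^r_K$, with coordinates $x_j$ and equations $h_l$. Since $C$ is regular, its ideal in $\O_{\A^r,P}$ is generated by a regular sequence $z_1,\dots,z_{r-1}$. Write $h_l=\sum_ib_{li}z_i$. The matrix $(b_{li})$, restricted to $C$, presents the $\O$-module $I/I^2$. Its minors of size $r-e$ therefore generate $\Fitt_{e-1}(I/I^2)$. On $C$ we have
\[
 \frac{\partial h_l}{\partial x_j}=\sum_ib_{li}\frac{\partial z_i}{\partial x_j}.
\]
The ideal $\J_Y$ is generated by the minors of size $r-e$ of $(\partial h_l/\partial x_j)$. So the Cauchy--Binet formula gives $\J_Y\O\subset\Fitt_{e-1}(I/I^2)$.

Put $M=I/(g_1,\dots,g_{e-1})$. As $\O$ is a discrete valuation ring, $I/I^2$ is the direct sum of its torsion submodule and the free module on the $g_j$. Hence $M\otimes\O$ is isomorphic to this torsion submodule, and
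\[
 \Fitt_{e-1}(I/I^2)=\Fitt_0(M\otimes\O)=\Fitt_0(M)\O .
\]
The assertion follows from $\Fitt_0(M)\subset\Ann(M)=J$.
\end{proof}

\begin{proposition}\label{prop:link}
Let $\Delta\subset Y$ be a closed subscheme of dimension less than $e$ which does not contain $C$. There are forms $G_1,\dots,G_{e-1}$ vanishing on $C$ with the following properties, where $\Gamma:=V(G_1,\dots,G_{e-1})$.

\sn
$\mathrm{(a)}$ For each $j$, the scheme $V(G_1,\dots,G_j)$ has pure dimension $e-j$, and its intersection with $\Delta$ has dimension at most $\max(\dim\Delta-j,0)$. In particular $\Gamma\cap\Delta$ is finite.

\sn
$\mathrm{(b)}$ The curve $C$ is a component of $\Gamma$ of multiplicity one.

\sn
$\mathrm{(c)}$ Let $S_0$ be a finite set of closed points of $\Delta$ containing $\Gamma\cap\Delta$. Let $f\in K(C)^\times$ satisfy
\[
 f\in1+\I_\Delta\J_Y\O_{C,P}\quad\text{for all }P\in C\cap\Delta .
\]
Then there are forms $\sigma_0,\sigma_1$ of the same degree $n$ such that
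\begin{itemize}
\item $\sigma_1-\sigma_0\in H^0(Y,\I_\Delta(n))$,
\item neither form vanishes at a point of $S_0$ or at a generic point of $\Gamma$,
\item $\sigma_1/\sigma_0$ restricts to $f$ on $C$ and to $1$ on every other reduced irreducible component of $\Gamma$.
\end{itemize}
\end{proposition}
\begin{proof}
\textit{Choice of the $G_j$}:
Let $\Sigma$ be a non-empty finite set of closed points of $C$ containing $C\cap\Delta$. At each $P\in\Sigma$ fix elements $g_{1,P},\dots,g_{e-1,P}$ as in Lemma \ref{lem:fitting}. Suppose that $G_1,\dots,G_{j-1}$ have been chosen. Consider the irreducible components of $V(G_1,\dots,G_{j-1})$, and those of positive dimension of its intersection with $\Delta$. The former have dimension at least $2$ and the latter lie in $\Delta$, so none of them is contained in $C$. Choose a closed point outside $C$ on each of them.

By (\ref{eq:serre}) for $\I_C$, there is a form $G_j$ which vanishes on $C$, does not vanish at these points, and is congruent to $g_{j,P}$ modulo $\m_P\I_C$ for all $P\in\Sigma$ (after trivializing $\O(1)$ at $P$). This gives (a).

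By Nakayama's lemma the $G_j$ satisfy the hypothesis of Lemma \ref{lem:fitting} at each $P\in\Sigma$. Let $\mathcal J$ be the annihilator of $\I_C/\I_\Gamma$. Then
\begin{equation}\label{eq:J}
 0\neq\J_Y\O_{C,P}\subset\mathcal J\O_{C,P}\qquad(P\in\Sigma).
\end{equation}
In particular $\I_C=\I_\Gamma$ at the generic point of $C$, which is (b). Moreover $\mathcal J$ vanishes on every other reduced component of $\Gamma$, because $\mathcal J\I_C\subset\I_\Gamma$ and $\I_C$ does not vanish on such a component.

\sn
\textit{Choice of $\sigma_0$ and $\sigma_1$}:
Let $S$ be the union of $S_0$ and the set of generic points of $\Gamma$, and let $A$ be the semi-local ring of $Y$ at $S$. The ring $A/\I_CA$ is the semi-local ring of $C$ at $C\cap\Delta$, or $K(C)$ if this set is empty. By (\ref{eq:J}), the function $f-1$ lies in the image of the ideal $\I_\Delta\mathcal JA$. Choose a lift $w$ in this ideal. Then $w$ restricts to $0$ on the other components of $\Gamma$.

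Since $w\in\I_\Delta A$, we can write $w=\tau/\sigma_0$, where $\sigma_0$ is a form of some degree $n$ which does not vanish on $S$, and $\tau\in H^0(Y,\I_\Delta(n))$. Put $\sigma_1=\sigma_0+\tau$. It does not vanish on $S_0$, because $\tau$ vanishes there. It does not vanish at the generic points of $\Gamma$, because $\sigma_1/\sigma_0=1+w$ takes the value $f$ or $1$ at these points.
\end{proof}

Let $Y^\circ\subset Y$ be a smooth open subset. If $e$ forms $H_1,\dots,H_e$ have finitely many common zeros, we write $[H_1,\dots,H_e]$ for the $0$-cycle of the scheme $V(H_1,\dots,H_e)\cap Y^\circ$. The forms are a regular sequence at each of its points. So if $\Gamma_i$ are the components of $V(H_1,\dots,H_{e-1})$ and $m_i$ their multiplicities, then
\begin{equation}\label{eq:cycle}
 [H_1,\dots,H_e]=\sum_im_i\dv(H_e|_{\Gamma_i})\quad\text{on }Y^\circ
\end{equation}
(\cite{Ful}, Lem.\ 1.7.2). This cycle is symmetric in the $H_j$, and additive with respect to products in each argument. With $G=(G_1,\dots,G_{e-1})$, Proposition \ref{prop:link} gives
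\begin{equation}\label{eq:link}
 \dv f=[G,\sigma_1]-[G,\sigma_0]\quad\text{on }Y^\circ .
\end{equation}

\section{Zariski--Nagata purity}\label{sec:purity}

We return to a perfect field $k$ and a reciprocity sheaf $F$.

\begin{proposition}\label{prop:proj}
Let $X$ be a normal projective variety and $D\subsetneq X$ a closed subscheme with smooth complement $U$. Assume that $a\in F(U)$ is bounded by $D$ on every generic branch. Let $\varphi:C\to X_K$ be a $K$-morphism from a regular curve over a function field $K$, with $\varphi(C)\not\subset D_K$. Then $a(\varphi_*\dv f)=0$ for every $f\in K(C)^\times$ such that
\[
 f\in1+\I_D\J_X\O_{C,P}\quad\text{for all }P\in\varphi^{-1}(D_K).
\]
\end{proposition}
\begin{proof}
\textit{Reduction to complete intersections}:
Choose an embedding $\iota:C\hookrightarrow\PP^N_K$ with $N\ge2$. By $(\varphi,\iota)$ we regard $C$ as a curve in $Y:=X_K\times\PP^N$. Put
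\[
 e=\dim Y,\qquad\Delta=D_K\times\PP^N,\qquad Y^\circ=U_K\times\PP^N .
\]
We also write $a$ for its pull-back to $U\times\PP^N$. Take $G,\sigma_0,\sigma_1$ as in Proposition \ref{prop:link}. By (\ref{eq:link}), we have to show that $a([G,\sigma_1])=a([G,\sigma_0])$.

\sn
\textit{Deformation of the curve}:
Let $T$ be the affine space over $K$ of all $(e-1)$-tuples of forms with the same degrees as the $G_j$. Write $G_t$ for the tuple corresponding to $t\in T$. For $i=0,1$, let $Z_i\subset Y\times T$ be the closed subscheme with fibers $V(G_t,\sigma_i)$. It is proper over $T$. Hence the points $t$ over which both fibers are finite and disjoint from $\Delta$ form an open subset $T^\circ$. This subset contains the $K$-rational point $t_0$ given by $G$.

Over $T^\circ$, the scheme $Z_i$ is finite, and it is cut out by $e$ equations in $Y^\circ\times T^\circ$, which is smooth of relative dimension $e$. It is therefore flat over $T^\circ$. So it defines a finite correspondence from $T^\circ$ to $U\times\PP^N$, whose restriction to any point is the cycle of the fiber. Put
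\[
 \theta:=Z_1^*a-Z_0^*a\in F(T^\circ).
\]
We want $\theta(t_0)=0$. By Theorem \ref{thm:saito}, it is enough to prove that $\theta$ vanishes in $F(L)$, where $L=K(T)$.

\sn
\textit{The generic curve}:
Let $\Gamma_L\subset Y_L$ be the zero scheme of the generic tuple. By Bertini's theorem (\cite{Jou}, Thm.\ 6.3), it is a curve which misses every closed $K$-subscheme of $Y$ of dimension at most $e-2$. Its intersection with any smooth locally closed $K$-subscheme of dimension $e-1$ is finite and \'etale over $L$.

Let $P$ be a point of $\Gamma_L\cap\Delta_L$, and let $\eta$ be its image in $X$. By the first property, $\eta$ has codimension one. As $X$ is normal and $k$ is perfect, the prime divisor $\ol{\{\eta\}}$ is principal and smooth near $\eta$. By the second property, its local equation generates the maximal ideal of $\O_{\Gamma_L,P}$, and $L(P)/L$ is separable. Thus $\Gamma_L$ is regular at $P$, and $P$ defines a generic branch of $(X,D)$.

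Now $u=\sigma_1/\sigma_0$ is a non-zero rational function on each component of $\Gamma_L$. It lies in $1+\I_D\O_{\Gamma_L,P}$ for every such $P$, since $\sigma_0$ does not vanish at $P$ and $\sigma_1-\sigma_0$ is a section of $\I_\Delta(n)$. By hypothesis, all the local symbols $(a,u)_P$ at these points vanish. The reciprocity law (\ref{eq:WR}) on the normalization of each component, together with (\ref{eq:cycle}), shows that $\theta=0$ in $F(L)$.
\end{proof}

\begin{theorem}\label{thm:normal}
Let $X$ be a normal variety and $D\subsetneq X$ a closed subscheme with smooth complement $U$. Let $X'$ be the blow-up of $\I_D\J_X$, and let $E$ be the divisor defined by $\I_D\J_X\O_{X'}$. If $a\in F(U)$ is bounded by $D$ on every generic branch, then
\[
 a\in\tF(X',E).
\]
The hypothesis holds if $c_\eta(a)\le v_\eta(D)$ for all $\eta\in D$ of codimension one in $X$.
\end{theorem}
\begin{proof}
The last assertion is Lemma \ref{lem:bounded} (ii). By the sheaf property we may assume that $X$ is affine. Choose a normal projective variety $\ol X$ and an effective Cartier divisor $B$ with $X=\ol X\ssm B$. Choose $n\ge1$ which is at least $c_\eta(a)$ for all generic points $\eta$ of $B$. Let $\ol D$ be the closure of $D$, and define $D_1\subset\ol X$ by the ideal $\I_{\ol D}\I_B^n$.

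The section $a$ is bounded by $D_1$ on every generic branch of $(\ol X,D_1)$. For branches through $X$ this is the hypothesis, and for branches through $B$ it is Lemma \ref{lem:bounded} (ii). Let $\ol X'$ be the blow-up of $\I_{D_1}\J_{\ol X}$, with exceptional divisor $E_1$. Then $\ol X'\ssm E_1=U$. By Propositions \ref{prop:proj} and \ref{prop:modulus} (i), the pair $(\ol X',E_1)$ is a modulus for $a$.

Finally $E_1=\ol E+nB'$, where $B'$ is the pull-back of $B$ and $\ol E$ is an effective Cartier divisor extending $E$. Since $X'=\ol X'\ssm B'$, this proves $a\in\tF(X',E)$.
\end{proof}

When $X$ is smooth and $D$ is a Cartier divisor, $(X',E)=(X,D)$ and the theorem is Zariski--Nagata purity. In the opposite case, where $D$ has codimension at least two, it gives a bound which depends on neither $F$ nor $a$.

\begin{corollary}
Let $X$ be a normal variety with reduced singular locus $Z$, and let $a\in F(X\ssm Z)$. For every birational morphism $X''\to X$ from a normal variety and every point $\eta\in X''$ of codimension one, we have
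\[
 c_\eta(a)\le v_\eta(\I_Z\J_X).
\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:normal} with $D=Z$, for which there is no generic branch. Near $\eta$ the morphism lifts to $X'$, and we conclude by Proposition \ref{prop:modulus} (ii).
\end{proof}

For the rest of this section, $X$ is a smooth variety of dimension $d$, $D$ is an effective Cartier divisor, and $U=X\ssm D$. Blow up $X\times X$ along the diagonally embedded $D$. The \textit{dilatation} $W=(X\times X)^{(D)}$ is the open subset of this blow-up on which the exceptional divisor coincides with both $p_1^*D$ and $p_2^*D$.

Locally, let $x_j$ be \'etale coordinates on $X$ and $\delta$ an equation of $D$. Then $W$ is obtained near the diagonal by adjoining the functions
\[
 y_j=(p_2^*x_j-p_1^*x_j)/p_1^*\delta
\]
and inverting $p_2^*\delta/p_1^*\delta$. Hence $W$ is smooth over $X$ via $p_1$, and it contains $U\times U=p_1^{-1}(U)$ as a dense open subset. The diagonal lifts to a section $X\to W$, given by $y_j=0$.

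\begin{lemma}\label{lem:fromAS}
If $b=p_1^*a-p_2^*a$ lies in $F(W)$, then $a$ is bounded by $D$ on every generic branch.
\end{lemma}
\begin{proof}
The pull-back of $b$ to the diagonal section vanishes on $U$, and hence on $X$ by Theorem \ref{thm:saito}.

Let $(C,P,\varphi)$ be a generic branch over $K$, and put $m=v_P(\varphi^*D)$. Let $f\in1+\m_P^m$, and let $t$ be a uniformizer. Since $\kappa=K(P)$ is separable over $K$, the $K$-algebra $\O_P^h$ is the henselization of $\kappa[t]$ at the origin. It therefore has a $\kappa$-automorphism $\rho$ with $\rho(t)=tf$, and $\rho$ is the identity modulo $\m_P^{m+1}$.

Let $\varphi':\Spec\O_P^h\to X$ be the composite of $\varphi$ with the automorphism induced by $\rho^{-1}$. The morphisms $\varphi'$ and $\varphi$ agree modulo $\m_P^{m+1}$. So $(\varphi',\varphi)$ lifts to $W$, and the lift sends the closed point into the diagonal section. Writing $\alpha=\varphi^*a$, we find that $\rho^{-1}\alpha-\alpha$ lies in $F(\O_P^h)$ and has value $0$ at $P$. Proposition \ref{prop:symbol} (d) and (b) give
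\[
 (\alpha,f)_P=(\alpha,\rho t)_P-(\alpha,t)_P=(\rho^{-1}\alpha-\alpha,t)_P=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:toAS}
If $a\in\tF(X,D)$, then $p_1^*a-p_2^*a\in F(W)$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:saito}, it suffices to show that $p_1^*a-p_2^*a\in F(R)$ for the local ring $R$ of $W$ at a generic point of $p_1^{-1}(D)$. Let $\pi$ be a uniformizer of $R$ and $L$ its fraction field. The projections give two sections $\psi_1,\psi_2$ of $X_R$. They pull $\I_D$ back to the same non-zero ideal $\mathfrak d\subsetneq R$, and they are congruent modulo $\mathfrak d$. In particular they have the same closed point $x$.

We may assume that $X$ is affine, so that $U$ is affine. By Chow's lemma and Proposition \ref{prop:modulus} (i), the section $a$ has a modulus $(\ol X,E)$ with $\ol X$ a projective variety containing $X$ and $E|_X=D$.

\sn
\textit{A relative curve through both sections}:
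Choose $t_1,\dots,t_d\in\O_{X_R,x}$ generating the ideal of $\psi_1$. After an $R$-linear change of these generators, we may assume that $\psi_2^*t_j=0$ for $j<d$. Put $t=t_d$ and $c=\psi_2^*t\in\mathfrak d$.

The surjectivity (\ref{eq:serre}) holds equally over $R$. As in the proof of Proposition \ref{prop:link}, we can therefore choose forms $G_1,\dots,G_{d-1}$ on $\ol X_R$ which vanish on both sections, satisfy $G_j\equiv t_j$ modulo $\m_x^2$, and cut the special fibers of $\ol X_R$ and $E_R$ down to dimensions $1$ and at most $0$. Let $\Gamma=V(G_1,\dots,G_{d-1})$. Then $\Gamma\cap E_R$ is finite over $R$. The ring $\O=\O_{\Gamma,x}$ is regular with parameters $\pi,t$, and the sections $\psi_1,\psi_2$ are the Cartier divisors on $\Gamma$ with equations $t$ and $t-c$.

\sn
\textit{Moving the divisor $\psi_2-\psi_1$ into $U_R$}:
Let $\mathcal L=\O_\Gamma(\psi_2-\psi_1)$, with its canonical rational section $s$. Let $\delta$ be an equation of $E$ at $x$. Since $\psi_1^*\delta$ and $\psi_2^*\delta$ both generate $\mathfrak d$, we have $c\in(\delta,t)$ and $c\in(\delta,t-c)$. Hence $t$ and $t-c$ generate the same ideal of the local ring $\O/\delta$, and so they differ there by a unit. It follows that $\mathcal L|_{\Gamma\cap E_R}$ has a nowhere vanishing section $\varepsilon$ which agrees with $s$ away from $x$.

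For $n\gg0$, choose $s_0\in H^0(\Gamma,\O(n))$ nowhere vanishing on $\Gamma\cap E_R$, and choose $s_1\in H^0(\Gamma,\mathcal L(n))$ restricting to $\varepsilon s_0$ on $\Gamma\cap E_R$. The zero scheme $Z_i$ of $s_i$ is proper over $R$ and lies in the affine scheme $U_R$. So it is finite over $R$. It is locally cut out by $d$ equations in $U_R$, so it is also flat. Thus $Z_i^*a\in F(R)$.

On the generic fiber $\Gamma_L$, the function $s_1/(ss_0)$ is congruent to $1$ modulo $E$, and its divisor is $Z_1-Z_0-\psi_2+\psi_1$. By Proposition \ref{prop:modulus} (i), applied to the normalized components of $\Gamma_L$, we obtain
\[
 \psi_2^*a-\psi_1^*a=Z_1^*a-Z_0^*a\in F(R).\qedhere
\]
\end{proof}

Following \cite{RS1}, Def.\ 1.3, we say that $F$ has \textit{level} $n$ if the following holds for every smooth $S$. A section of $F(\A^1\times S)$ lies in $F(S)$ as soon as its restriction to $\A^1_z$ lies in $F(z)$ for all points $z\in S$ with $\dim\ol{\{z\}}\le n-1$.

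\begin{theorem}\label{thm:main}
Let $X$ be a smooth variety over a perfect field, $D$ an effective Cartier divisor on $X$, and $a\in F(X\ssm D)$. The following are equivalent.

\sn
$\mathrm{(i)}$ $a\in\tF(X,D)$.

\sn
$\mathrm{(ii)}$ $c_\eta(a)\le v_\eta(D)$ for all generic points $\eta$ of $D$.

\sn
$\mathrm{(iii)}$ $p_1^*a-p_2^*a\in F((X\times X)^{(D)})$.

\sn
If $F$ has level $n$, they are also equivalent to the following.

\sn
$\mathrm{(iv)}$ Let $h:Z\to X$ be a morphism from a smooth affine variety of dimension at most $n$, such that $h^*D$ is a divisor with smooth support. Then $c_\zeta(h^*a)\le v_\zeta(h^*D)$ for all generic points $\zeta$ of $h^*D$.
\end{theorem}
\begin{proof}
Condition (i) implies (ii) and (iv) by Proposition \ref{prop:modulus} (ii), and it implies (iii) by Lemma \ref{lem:toAS}. By Theorem \ref{thm:normal}, condition (i) holds as soon as $a$ is bounded by $D$ on all generic branches. This follows from (ii) by Lemma \ref{lem:bounded}, and from (iii) by Lemma \ref{lem:fromAS}. It remains to deduce it from (iv).

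\sn
\textit{The symbol as the value on a $0$-cycle}:
Let $(C,P,\varphi)$ be a branch over $K$, and let $f\in1+\I_D\O_{C,P}$. Take any modulus $(X_1,E_1)$ for $a$, and let $\varphi_1:C\to X_1$ extend the restriction of $\varphi$ to the generic point. Then $\varphi_1(P)\in E_1$. Choose $g\in K(C)$ sufficiently close to $f-1$ at $P$, and lying in $\I_{E_1}\O_{C,Q}$ at the other points $Q$ above $E_1$. By (\ref{eq:WR}) and Lemma \ref{lem:bounded} (i), we have
\begin{equation}\label{eq:level}
 (\varphi^*a,f)_P=-a(\varphi_{1*}\dv(1+g)).
\end{equation}
Write $g=s_1/s_0$ as a quotient of sections of a line bundle, with $s_0$ non-vanishing at the points above $E_1$.

\sn
\textit{Spreading out}:
These data extend to a flat projective family $\mathcal C\to S$ of Cohen--Macaulay curves, where $S$ is a smooth variety with function field $K$. After shrinking $S$, we may assume the following. The scheme $\varphi_1^{-1}(E_1)$ is finite over $S$ and is a disjoint union $\mathcal P\sqcup\mathcal Q$, where $\mathcal P$ has generic point $P$. The morphism $\varphi$ is defined near $\mathcal P$. The section $s_0$ does not vanish on $\mathcal P\sqcup\mathcal Q$. The function $g$ is a section of $\I_D\O_{\mathcal C}$ near $\mathcal P$ and of $\I_{E_1}\O_{\mathcal C}$ near $\mathcal Q$.

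Let $\lambda$ be the coordinate of $\A^1$. The zero scheme of $s_0+\lambda s_1$ maps to $U$. After shrinking $S$ once more, it is finite and flat over $\A^1\times S$. Evaluating $a$ on it gives a section $\theta\in F(\A^1\times S)$.

\sn
\textit{Constancy of $\theta$}:
Let $z\in S$ be a point with $\dim\ol{\{z\}}\le n-1$, and let $C'$ be the normalization of a reduced component of $\mathcal C_z$. Consider the local symbols $(a,1+\lambda g)$ on $C'\otimes k(z)(\lambda)$. At the points above $\mathcal Q$ they vanish by Lemma \ref{lem:bounded} (i). The local ring of $C'$ at a point above $\mathcal P$ is the local ring of a smooth affine variety $Z$ of dimension at most $n$ at the generic point of a smooth divisor. So at the points above $\mathcal P$ the symbols vanish by (iv) and Lemma \ref{lem:bounded} (ii), applied to $Z$.

By (\ref{eq:WR}) and Theorem \ref{thm:saito}, the restriction of $\theta$ to $\A^1_z$ equals its value at $\lambda=0$. Since $F$ has level $n$, it follows that $\theta\in F(S)$. Comparing $\lambda=1$ with $\lambda=0$ at the generic point of $S$, we see that the right-hand side of (\ref{eq:level}) is zero.
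\end{proof}

\section{Chow groups of singular varieties}\label{sec:chow}

In this section $k$ is an arbitrary field. Let $X$ be a quasi-projective $k$-variety. Let $Z\subset X$ be a reduced closed subscheme of codimension at least two such that $U=X\ssm Z$ is smooth. Following \cite{Mor}, Def.\ 1.1, the group $\CH_0(X;Z)$ is the quotient of the group of $0$-cycles on $U$ by the divisors of rational functions on closed integral curves of $X$ which do not meet $Z$. If $X$ is normal and $Z$ is its singular locus, this is the Levine--Weibel Chow group $\CH_0(X)$.

Let $\pi:X'\to X$ be a proper birational morphism which is an isomorphism over $U$, and let $E\subset X'$ be a closed subscheme with support $\pi^{-1}(Z)$. The \textit{Chow group with modulus} $\CH_0(X'|E)$ is the quotient of the group of $0$-cycles on $U$ by the cycles $\varphi_*\dv f$. Here $\varphi:C^\circ\to X'$ is the normalization of a closed integral curve not contained in $E$, and $f\equiv1$ modulo $\varphi^*E$. A closed curve in $X$ which misses $Z$ is also closed in $X'$ and misses $E$. Hence there is a canonical surjection
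\begin{equation}\label{eq:BS}
 \CH_0(X;Z)\longrightarrow\CH_0(X'|E).
\end{equation}

\begin{theorem}\label{thm:BS}
If $\I_E\subset\I_Z\J_X\O_{X'}$, then the map $(\ref{eq:BS})$ is bijective.
\end{theorem}
\begin{proof}
Consider a relation in $\CH_0(X'|E)$. After composing with $\pi$, it is given by a finite morphism $\varphi:C^\circ\to X$ and a function $f$ which is congruent to $1$ modulo $\I_Z\J_X$ at the points above $Z$. We show that $\varphi_*\dv f$ vanishes in $\CH_0(X;Z)$.

\sn
\textit{Compactification}:
Let $C$ be the regular curve containing $C^\circ$. Let $\ol X$ be a projective variety containing $X$ as an open subset, and let $\ol Z$ be the closure of $Z$. The scheme-theoretic intersection of $\ol Z$ with the image of $C$ is finite. Blow up the part of this intersection which lies outside $X$. This separates the two strict transforms there, so we may assume that every point of $C$ above $\ol Z$ lies in $C^\circ$.

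Embed $C$ in $Y=\ol X\times\PP^N$ with $N\ge2$, as in the proof of Proposition \ref{prop:proj}. Put
\[
 e=\dim Y,\qquad\Delta=\ol Z\times\PP^N,\qquad Y^\circ=U\times\PP^N .
\]
Take $G_1,\dots,G_{e-1}$ as in Proposition \ref{prop:link}. Since $\dim\Delta\le e-2$, the surface $\Theta=V(G_1,\dots,G_{e-2})$ meets $\Delta$ in a finite set $S_0$. Take $\sigma_0,\sigma_1$ for this $S_0$ and for $f$. Write $\langle H,H'\rangle:=[G_1,\dots,G_{e-2},H,H']$ and $G_*:=G_{e-1}$. By (\ref{eq:link}), we have
\[
 \dv f=\langle G_*,\sigma_1\rangle-\langle G_*,\sigma_0\rangle\quad\text{on }Y^\circ .
\]

\sn
\textit{Moving away from $\Delta$}:
Each $\Theta\cap V(\sigma_i)$ is a curve, because it meets the ample divisor $V(G_*)$ in a finite set. Choose forms $H,H'$ with $\deg H'=\deg H+\deg G_*$, such that neither vanishes at a point of $S_0$ or on a component of these two curves. Then all four of
\[
 \Theta\cap V(\sigma_0),\qquad\Theta\cap V(\sigma_1),\qquad\Theta\cap V(H),\qquad\Theta\cap V(H')
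\]
are curves disjoint from $\Delta$.

Call a $0$-cycle on $Y^\circ$ \textit{trivial} if it is the restriction of a sum of divisors of rational functions on integral curves in $Y\ssm\Delta$ which are closed in $Y$. The projection $X\times\PP^N\to X$ is proper. So the push-forward of a trivial cycle vanishes in $\CH_0(X;Z)$ (\cite{Ful}, Prop.\ 1.4). By (\ref{eq:cycle}), the function $HG_*/H'$ on $\Theta\cap V(\sigma_i)$ shows that
\[
 \langle G_*,\sigma_i\rangle+\langle H,\sigma_i\rangle-\langle H',\sigma_i\rangle
\]
is trivial for $i=0,1$. The function $\sigma_1/\sigma_0$ on $\Theta\cap V(H)$ and on $\Theta\cap V(H')$ shows that
\[
 \langle H,\sigma_1\rangle-\langle H,\sigma_0\rangle\quad\text{and}\quad\langle H',\sigma_1\rangle-\langle H',\sigma_0\rangle
\]
are trivial. Combining these four cycles, we conclude that $\dv f$ is trivial on $Y^\circ$. Its push-forward to $U$ is $\varphi_*\dv f$, and the theorem follows.
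\end{proof}

Over a perfect field, the non-smooth locus of a normal variety is its singular locus and has codimension at least two. We obtain the following.

\begin{corollary}\label{cor:BS}
Let $X$ be a normal quasi-projective variety over a perfect field, with reduced singular locus $Z$, and let $\pi:X'\to X$ and $E$ be as above. Then $\CH_0(X)\simeq\CH_0(X'|E)$ whenever $\I_E\subset\I_Z\J_X\O_{X'}$. In particular, let $\pi$ be a desingularization whose reduced exceptional locus $E_0=\pi^{-1}(Z)_{\mathrm{red}}$ is a divisor. Then
\[
 \CH_0(X)\stackrel{\simeq}{\longrightarrow}\CH_0(X'|rE_0)
\]
for every $r$ such that $\I_{E_0}^r\subset\I_Z\J_X\O_{X'}$, and hence for all sufficiently large $r$.
\end{corollary}

\end{document}
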